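# Recombination mixes in a bounded number of steps on lattice domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Recombination (ReCom) is the standard Markov chain for sampling balanced districting plans, yet no mixing bound has been known for it on the square grid with three or more districts. Fix the number $k$ of districts and a planar domain, discretised by $N$ lattice points. We prove that, from any warm start, ReCom comes within any fixed distance of the balanced spanning tree distribution after a number of recombinations that does not depend on $N$. Recursive bipartition provides a warm start, and exact balance is allowed. We also determine the number of balanced forests up to constant factors, and obtain an approximate sampler that runs in time $O(N^2\log^2N)$ for every fixed $k$.

## 1. Introduction

### 1.1 The problem

Let $\tau(H)$ be the number of spanning trees of $H$. A *plan* of an $N$-vertex graph $G$ is an ordered partition $(A_1,\dots,A_k)$ into connected *districts*. Its weight is $\prod_i\tau(A_i)$.

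For a size vector $a$, let $Z(G;a)$ be the total weight of plans with $|A_i|=a_i$. This is the number of spanning forests with labelled components of these sizes. Let $\pi_a$ be the corresponding law on plans or forests.

Given integers $a_-\le N/k\le a_+$, a plan is *balanced* if all its sizes lie in $[a_-,a_+]$. *Exact balance* means $a_-=a_+$. The target distribution $\pi$ is proportional to weight on balanced plans.

ReCom was introduced in [10]. We study two versions that are reversible for $\pi$. Each picks a uniformly random pair of districts and does nothing unless their union $R$ is connected.

* **Heat-bath ReCom** replaces the pair by a balanced split $(A,B)$ of $R$, chosen with probability proportional to $\tau(A)\tau(B)$.
* **Reversible ReCom** [6] draws one uniform spanning tree of $R$. It selects each edge that gives a balanced split with probability $1/m$, where $m$ is an upper bound on the number of such edges ($m=1$ under exact balance). It accepts the split, in random order, with probability $1/|E(A,B)|$. So it moves to $(A,B)$ with probability $\tau(A)\tau(B)/(2m\tau(R))$.

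A heat-bath step is a Reversible ReCom step repeated on the same pair until it accepts.

### 1.2 Previous results

Cannon, Pegden and Tucker-Foltz [7] proved a conjecture of Charikar, Liu, Liu and Vuong [9]: on the square grid, a fraction $\Omega(N^{-4(k-1)})$ of the $k$-component forests are exactly balanced. They deduced an exact rejection sampler with running time $O(N^{3k-2}\log N)$. For $k=2$, each trial can be run in linear time [8].

For ReCom itself, the known mixing results are negative. It is exponentially slow on certain thin subgraphs of the grid [9]. Gold [13] constructed 3-district plans of the square grid that Reversible ReCom takes exponential time to leave, so a hypothesis on the initial plan is needed.

Irreducibility is known in special cases, such as three districts with tolerance $\pm1$ [5], see also [12], and in a continuum model [2]. The 2026 account [1] lists three obstacles: there is no mixing analysis, there is no general irreducibility result under exact balance, and the provable samplers have $k$ in the exponent.

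### 1.3 New results

A *domain* is a nonempty bounded connected open set $W\subset\mathbb R^2$, with area $|W|$. Let $G_n$ be a finite connected induced subgraph of $n^{-1}\mathbb Z^2$ with $N$ vertices, where $n$ ranges over an infinite set. Write $G_n\to W$ if:

1. for each compact $K\subset W$, all lattice points of $K$ lie in $G_n$ for large $n$;
2. $N/n^2\to|W|$;
3. the complement of $G_n$ has a bounded number of components, counting diagonal neighbours as adjacent.

The $n\times n$ grid is the basic example. Holes and rough boundaries are allowed.

Initial laws $\mu_n$ are *warm* if $\pi(B_n)\to0$ implies $\mu_n(B_n)\to0$. The *seed* is the following form of recursive bipartition. Choose a balanced size vector uniformly. Then split off $A_1,A_2,\dots$ in turn, each time using the tree-weighted law on two-part plans of the remaining region.

**Theorem 1.** Fix $k\ge2$. Let $G_n\to W$ and $\liminf a_-/N>0$. The seed succeeds with probability tending to one, and its law given success is warm. For every warm start,
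$$\|\mu_nP^{t_n}-\pi\|_{TV}\to0$$
in each of the following cases:

* (a) $P$ is heat-bath ReCom and $t_n\to\infty$, however slowly;
* (b) $P$ is Reversible ReCom and $t_n/(mN)\to\infty$.

Equivalently, for each $\delta>0$, a bounded number of heat-bath steps gives error at most $\delta$ for all large $n$. Under exact balance, Reversible ReCom needs $O(N)$ steps.

**Theorem 2.** Fix $k$ and $\alpha>0$, and let $G_n\to W$. For large $n$ and all size vectors with $\min a_i\ge\alpha N$,
$$c\,N^{-(k-1)}\le Z(G_n;a)/\tau(G_n)\le C\,N^{-(k-1)}.$$

For $k=2$ and exact balance, Theorem 2 shows that Reversible ReCom accepts with probability $\Theta(1/N)$. So the order $N$ above cannot be improved in general.

**Corollary 3.** Fix $k\ge 2$, let $G_n\to W$, and impose exact balance.

* (a) A fraction $\Theta(N^{-2(k-1)})$ of the $k$-component spanning forests are balanced.
* (b) One communicating class of ReCom has $\pi$-measure $1-o(1)$.
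* (c) For each fixed $\delta>0$, one can sample from $\pi$ with total variation error $\delta$ in time $O(N^2\log^2N)$.

The constants depend on $k$, $\delta$ and the domain, and our proof does not make them explicit. We make no claim for growing $k$, or for the mixing of the original non-reversible chain of [10], whose stationary law is not $\pi$.

**Outline.** Sections 2–4 prove local limit estimates for the component sizes. Section 5 shows that typical districts converge to domains. The key point is that a district with a bottleneck could be split in too many ways, contradicting the upper bound for $k+1$ districts. Section 6 proves by induction on $k$ that almost invariant functions are almost constant.

Steering Wilson's algorithm along tubes follows [7]. Lemmas 5 and 6 adapt arguments of Schramm [17]. Bounding a characteristic function through conditional independence goes back to [11]. Results related to Lemma 4 appear in [4], and our proof uses the dimension-counting device of Colding–Minicozzi and Kleiner [14].

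## 2. Estimates for uniform spanning trees

Constants $c,C>0$ may depend on $k$ and on fixed geometric data, but not on $n$, which is large. We write $G=G_n$, and $T$ denotes a uniform spanning tree. Distances are in the sup norm. We identify a planar set with its lattice graph and ignore roundings of size $O(1/n)$. A *polygon* is the closed region bounded by a simple closed axis-parallel curve. For a square $Q$, $\lambda Q$ is its concentric dilate.

We use the following standard facts [15, 16].

* **Kirchhoff.** Identifying two vertices multiplies $\tau$ by the effective resistance between them.
* **Wilson.** A spanning forest is *rooted at* a subforest $\Xi$ if it contains $\Xi$ and each of its components contains exactly one component of $\Xi$. A uniform such forest is generated by loop-erased walks, started in any order. The *branch* from a vertex is its path to $\Xi$.
* **Tubes.** Random walk follows a given polygonal curve to within $\varepsilon$ with probability at least $c$, depending only on $\varepsilon$ and the length. In particular it can close a loop in an annulus, and so hit every path crossing that annulus.
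* **Beurling.** If a path joins $B(z,\eta)$ to the outside of $B(z,s)$, a walk from $B(z,2\eta)$ leaves $B(z,s)$ without hitting it with probability at most $C(\eta/s)^{1/2}$.

A *host* for a polygon $S^+$ is a connected multigraph obtained from $S^+$ by identifying some boundary vertices and attaching further vertices and edges at the boundary. Conditioning a uniform spanning tree on all edges outside $S^+$ gives the uniform spanning tree of a host.

**Lemma 4.** Let $S\subset\operatorname{int}S^+$ be polygons. For any two hosts for $S^+$, the laws of $T\cap E(S)$ agree up to a factor $C$.

*Proof.* Let $\partial$ be the set of boundary vertices of $S$. For a host $H$ and $u:\partial\to\mathbb R$, let $\Lambda_H(u)$ be the least Dirichlet energy, on the edges outside $S$, of an extension of $u$. Let $\bar u$ be the minimiser. This form vanishes only on constants. If $w$ is the fully wired host, then $\Lambda_H\le\Lambda_w$. Let $\lambda_1\ge\lambda_2\ge\dots\ge1$ be the eigenvalues of $\Lambda_w$ relative to $\Lambda_H$, modulo constants.

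The possible values $\omega$ of $T\cap E(S)$ are the forests on $S$ whose components all meet $\partial$. Let $V_\omega$ be the space of functions on $\partial$ that are constant on components and vanish at a fixed vertex, with its basis of indicators. By the matrix-tree theorem and Schur complementation, $\omega$ occurs in $D_H\det(\Lambda_H|V_\omega)$ trees, where $D_H$ does not depend on $\omega$. By interlacing,
$$1\le\frac{\det(\Lambda_w|V_\omega)}{\det(\Lambda_H|V_\omega)}\le\prod_j\lambda_j .$$
It therefore suffices to bound this product.

Take a Lipschitz cutoff $0\le\chi\le1$ that equals 1 near $S$ and vanishes near and outside $\partial S^+$. Let $X\subset\operatorname{int}S^+\setminus S$ be a closed polygonal annulus containing a neighbourhood of the support of $\nabla\chi$. For any constant $b$, testing $\Lambda_w$ with $b+\chi(\bar u-b)$ gives
$$\Lambda_w(u)^{1/2}\le\Lambda_H(u)^{1/2}+Cn^{-1}\|\bar u-b\|_{\ell^2(X)}.$$
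The Poincaré inequality on $X$ yields $\lambda_1\le C$.

Next, tile a fixed neighbourhood of $X$ by $O(h^{-2})$ squares of small side $h$, and require $\bar u$ to have mean zero on each. These are $O(h^{-2})$ linear conditions on $u$. Poincaré on the tiles gives $n^{-1}\|\bar u\|\le Ch\|\nabla\bar u\|$. Since $\bar u$ is harmonic there, Caccioppoli's inequality gives $\|\nabla\bar u\|\le Cn^{-1}\|\bar u\|$. In each case the norm on the right is over a slightly larger set. Alternating the two,
$$n^{-1}\|\bar u\|_{\ell^2(X)}\le Ch^3\Lambda_H(u)^{1/2}.$$
By min–max, $\lambda_j\le1+Cj^{-3/2}$, so the product is bounded. ∎

**Lemma 5.** Let $K\subset W$ be compact and $\delta>0$ small. Consider the uniform forest rooted at $\Xi$, whose components have diameter at least $d$.

* (a) There is $\rho>0$ such that, if every point within $\delta$ of $K$ is within $\rho$ of $\Xi$, then with probability at least $1-\delta$ all branches from $K$ have diameter at most $\delta$.
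* (b) If $K$ is connected and meets $\Xi$, then with probability at least $c(K,\delta,d)$ all branches from $K$ stay within $\delta$ of $K$.

*Proof.* (a) Put $\rho_j=2^{-j}\rho$. At stage $j\ge1$, add the branches from a $\rho_j$-net of the $10\sqrt{\rho_j}$-neighbourhood of $K$. Stop when the net contains every vertex there.

Until it has moved distance $\sqrt{\rho_j}$, a walk from a net point stays within $2\rho_j$ of the forest of stage $j-1$. So it moves that far without hitting this forest with probability at most $\exp(-c\rho_j^{-1/2})$. Both $\sum_j\rho_j^{-2}\exp(-c\rho_j^{-1/2})$ and $\sum_j\sqrt{\rho_j}$ tend to zero with $\rho$, which proves (a).

(b) Start walks from a sufficiently fine fixed net of the $\delta/4$-neighbourhood of $K$. With probability at least $c$, each follows a curve within $\delta/2$ of $K$ that ends by circling a point of $\Xi\cap K$, and so is stopped. Then apply (a) with $\delta/4$. ∎

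Given an edge set and $\eta<s$, a *strand at $z$* is a simple path that meets $B(z,\eta)$ and has both ends outside $B(z,s)$. Call $z$ a *single point* if it has a strand, and a *double point* if it has two disjoint strands. The *dual* of a forest consists of the dual edges that do not cross it.

**Lemma 6.** Fix squares $Q\subset\operatorname{int}Q^+$ and $s,\delta>0$. There is $\eta>0$, which may be taken arbitrarily small, such that for large $n$ and every host for $Q^+$ the following holds with probability at least $1-\delta$. Among points $z$ with $B(z,2s)\subset Q$, the single points of $T$ have area at most $\delta$, and the double points can be covered by squares of total side length at most $\delta$. The same holds for the dual of $T$.

*Proof.* The dual of a free tree is a wired tree. So by Lemma 4 it suffices to treat the wired tree of $Q^+$.

By Lemma 5(a), there is a union $Y$ of a bounded number $M$ of Wilson paths such that, with probability at least $1-\delta/2$, all branches from $Q$ to $Y$ have diameter at most $s/4$. On this event, every strand at $z$ lies in $Y$ inside $B(z,s/2)$. Indeed, truncate the strand where it leaves $B(z,s)$; a vertex of it outside $Y$ would lie on the branch from one of the two ends.

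The expected area of the $\eta$-neighbourhood of $M$ random walks tends to zero with $\eta$. This handles single points.

For double points, fix $s'\ll\min(s,\delta/M)$. Discard the squares of radius $3s'$ around the $2M$ endpoints of the Wilson paths. Fix a point $z$ of an $\eta$-grid at distance more than $2s'$ from all starting points, and put $B=B(z,2\eta)$. As the walks run, list two kinds of stopping time:

* *outgoing:* the walk reaches distance $4\eta$ from $z$ for the first time since a visit to $B$;
* *incoming:* it reaches distance $s'/2$ for the first time since being at distance at least $s'$.

After each listed time, the walk ends before its next listed time of the same kind with probability at least $c/\log(1/\eta)$. So the list has at most $\log^3(1/\eta)$ entries, except with probability $O(\eta^2)$.

At a listed time, consider the finished paths followed by the current loop erasure. Let $\Gamma$ be the first of these that meets $B$, cut at its first vertex in $B$. The time is *successful* if $\Gamma$ exists and the walk avoids it while doing the following:

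* for an outgoing time, reaching distance $s'$ before returning to $B$;
* for an incoming time, reaching $B$ before returning to distance $s'$.

Success is decided before the next listed time. Its conditional probability is $O(\eta^{1/2})$ for outgoing times, by Beurling. It is $O(\eta^c)$ for incoming times, since the walk may close a loop in each dyadic annulus.

Suppose an undiscarded double point lies within $\eta$ of $z$. Then the Wilson paths make two disjoint passages from distance $s'$ to $B$ and back. Once the first vertex of $Y\cap B$ has been visited for the last time by the walk that adds it, $\Gamma$ no longer changes. After that moment the walks make an outward, an inward and another outward crossing, all avoiding $\Gamma$. These give three successful times.

This has probability $O(\eta^{1+c}\log^9(1/\eta))$. There are $O(\eta^{-2})$ grid points, each contributing side length $2\eta$. So the expected total length tends to zero. ∎

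## 3. The upper bound

Fix *marks* $x_1,z_1,\dots,x_k,z_k$ at mutual distance at least $d$ in a fixed compact subset of $W$. Let $\mathcal M$ be the set of $k$-component spanning forests whose $i$th component contains $x_i$ and $z_i$. Vertices of that component have *label* $i$. Let $\xi_i$ be the path from $x_i$ to $z_i$.

**Lemma 7.**

* (a) $|\mathcal M|\le C\tau(G)$. More generally, let $Q\subset W$ be a fixed square at distance at least $d$ from the marks, and let $E$ be an event depending on the edges of $Q$. Then $|\mathcal M\cap E|\le C\tau(G)\,\mathbb P(T\in E)$.
* (b) Let $k=2$, and let $q_1,q_2$ be disjoint rectangles with $x_i,z_i$ at fixed interior points of $q_i$. Let $G$ be any connected induced lattice graph containing fixed neighbourhoods of both. Then at least $c\,\tau(G)R_{\rm eff}(q_1,q_2)$ forests in $\mathcal M$ have $\xi_i\subset q_i$ for $i=1,2$.

*Proof.* Fix disjoint paths $\xi_i$. Contract each to a vertex, and then identify these vertices one at a time. By Kirchhoff's formula, the number of forests in $\mathcal M$ with these paths is
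$$\#\{T:T\supset\xi_1\cup\dots\cup\xi_k\}\prod_{i=2}^kR_i,\tag{1}$$
where $R_i$ is the resistance across the $i$th identification. A tree determines the paths between its marks, so the first factors sum to at most $\tau(G)$.

(a) We show $R_i\le C$. Join $z_1$ to $z_i$ in $W\setminus Q$ by a path made of boundedly many axis-parallel segments. For each integer $1\le t\le cn$, take its translate by $(t,t)/n$, together with the square circuits of radius $t/n$ around $z_1$ and $z_i$. This set contains a route of length $O(n)$ from $\xi_1$ to $\xi_i$. Each edge lies on $O(1)$ routes. The average of the routes is thus a unit flow of energy $O(1)$, so $R_i\le C$.

The routes avoid $Q$. The same argument therefore applies after contracting a forest $\omega\subset E(Q)$ and deleting the rest of $E(Q)$. If that graph is disconnected, no forest of $\mathcal M$ restricts to $\omega$. Summing over $\omega\in E$ proves (a).

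(b) Consider the wired tree on a small neighbourhood of $q_i$. Let the walk from $x_i$ follow a straight tube to the boundary. Let the walk from $z_i$ follow a tube inside $q_i$ and circle $x_i$. So the marks are joined inside $q_i$ with probability at least $c$. By Lemma 4, this happens for both $i$ in $G$ with probability at least $c$. Now use (1) and $R_2\ge R_{\rm eff}(q_1,q_2)$. ∎

### Skeletons and active cells

Give $\mathcal M$ the uniform law. For a vertex set $H$ containing the marks, the *skeleton* $\mathrm{sk}_H$ is the union of all paths of the forest between vertices of $H$, including trivial paths. Given its skeleton, the forest is uniform among forests rooted at it.

Under this conditional law, for vertices $x,y$ and disjoint label sets $I,J$,
$$\mathbb P(\operatorname{label}x\in I,\ \operatorname{label}y\in J)\le\mathbb P(\operatorname{label}x\in I)\,\mathbb P(\operatorname{label}y\in J).\tag{2}$$
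Indeed, adding a branch from $x$ with label in $I$ can only reduce the chance that the walk from $y$ stops at a label in $J$.

Tile the plane by closed square *cells* of side $r$ lattice steps. A cell is *free* if $H$ contains its boundary and none of its interior. Given the skeleton, free cells are completed independently.

Colour each label red or blue. A free cell is *active* if its number of red vertices has conditional variance at least $c_0r^4$.

**Lemma 8.** For each $\delta>0$ there are $r_0,c_0>0$ with the following property. For $r\ge r_0$ and each cell $Q_0$, there is an event "$Q_0$ is good", depending on the edges of $5Q_0$, such that:

* (i) it has probability at least $1-\delta$ in every host for $7Q_0$;
* (ii) if $Q_0$ is good and contains both colours, and $3Q_0$ consists of free cells and contains no mark, then some cell of $3Q_0$ is active.

*Proof.* Rescale cells to side 1. Let $Q^\varepsilon$ be the set of points of a cell $Q$ at distance at least $\varepsilon$ from its boundary. A *bridge* between adjacent cells $Q,Q'$ is a path that has both ends on their common side, meets $Q^\varepsilon$ and $Q'^\varepsilon$, and stays within $20\varepsilon$ of the middle half of that side.

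Call $Q_0$ good if:

* consecutive cells of the ring of eight around $Q_0$ are joined by bridges;
* the double points in $3Q_0$, with $s=\varepsilon/4$, can be covered by squares of total side length $\varepsilon/10$.

To prove (i), place order $1/\varepsilon$ separated boxes of side $20\varepsilon$ along the middle half of a side. By Lemma 4, each contains a bridge with conditional probability at least an absolute constant: let a walk in the wired tree follow an S-shaped tube crossing the side three times. So choose $\varepsilon$ small, then $\eta$ by Lemma 6, and then $r_0$ large.

For (ii), note that bridges lie in the skeleton. The eight bridges and the eight sets $Q^\varepsilon$ form a ring surrounding $Q_0$. A red and a blue skeleton path both run from $\partial Q_0$ to marks, so both cross this ring. Hence one of the sets $Q^\varepsilon$ contains skeleton vertices of both colours.

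In that cell, each colour has a skeleton path of diameter at least $\varepsilon/3$ inside $Q^{\varepsilon/2}$. The projections of the double points have length at most $\varepsilon/10$. So there is a curve $\beta\subset Q^{\varepsilon/2}$ from the red skeleton to the blue skeleton that avoids double points and has at most three axis-parallel segments.

Every skeleton vertex inside $Q$ lies on a path reaching $\partial Q$ in both directions. Thus no point of $\beta$ is within $\eta$ of both colours of the skeleton. Let $b$ be the first point of $\beta$ at distance $\eta/2$ from the blue skeleton. Let $p$ be the last earlier point at distance $\eta/2$ from the red skeleton. Between $p$ and $b$, the curve stays at least $\eta/2$ from the skeleton.

A walk started near $p$ can hit red first by circling inside $B(p,\eta)$. It can hit blue first by following $\beta$ and circling inside $B(b,\eta)$. So each vertex of $B(p,\eta/8)$ takes each colour with probability at least some $c_1>0$.

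By Beurling, two vertices of $B(p,\kappa\eta)$ have different colours with probability $O(\kappa^{1/2})$. For small $\kappa$, their red indicators therefore have covariance at least $c_1^2/2$. All other covariances are nonnegative by (2). So $Q$ is active for a suitable $c_0$. ∎

### Fourier decay

For $\theta\in[-\pi,\pi]^{k-1}$, put $\theta_k=0$ and $|\theta|=\max_i|\theta_i|$. Let $a(F)$ be the size vector of $F$.

**Proposition 9.** Let $V\subset W$ be a domain, with all $z_i$ in a fixed compact subset of $V$. Let $H_0$ consist of the marks and any set of vertices outside $V$. Then
$$|\mathcal M|\cdot\mathbb E\,\Big|\mathbb E\big[e^{i\theta\cdot a(F)}\,\big|\,\mathrm{sk}_{H_0}\big]\Big|\le C\tau(G)\,e^{-cn\sqrt{|\theta|}}.$$

*Proof.* By Lemma 7(a) we may assume that $n\sqrt{|\theta|}$ is large. Join two labels if their $\theta_i$ are less than $|\theta|/k$ apart modulo $2\pi$. This graph is disconnected. So we can colour the labels, using both colours, with every red $\theta_i$ at least $|\theta|/k$ from every blue one modulo $2\pi$.

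Apply Lemma 8 with a small absolute $\delta$, and put $r=\max(r_0,\lfloor|\theta|^{-1/2}\rfloor)$. Let $H$ contain all vertices except the interiors of those cells that lie in $V$ and contain no mark. Since $\mathrm{sk}_H$ determines $\mathrm{sk}_{H_0}$, it suffices to prove the bound for $H$.

*Step 1: there are many active cells.* A path in $V$ from a red $z_i$ to a blue $z_j$ contains a red–blue edge. The duals of the red–blue edges have even degree at every face in $V$. They form no small cycle, because every component has diameter at least $d$. So they contain a path of diameter at least $c$ in a fixed compact subset of $V$.

Consequently there is a fixed finite family of small squares $Q\subset V$ such that, for every $F\in\mathcal M$, this path crosses $\frac12Q\setminus\frac14Q$ for some member $Q$ at distance at least $c$ from the marks. It yields a self-avoiding chain of $\ell\asymp n/r$ adjacent cells in $\frac12Q$, each containing both colours.

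There are $O(\ell^24^\ell)$ such chains in $Q$. Among any $\ell/2$ cells, at least $\ell/128$ have disjoint sevenfold dilates. So, for the tree $T$, the probability that some chain has at least half its cells bad is at most
$$C\ell^28^\ell\delta^{\ell/128}\le Ce^{-\ell}.$$
By Lemmas 7(a) and 8, all but $C\tau(G)e^{-\ell}$ forests of $\mathcal M$ have at least $c\ell$ active cells.

*Step 2: each active cell contributes a factor at most $1-c$.* Let $N_i$ count the interior vertices of the cell with label $i$, and put $\Phi=\sum_i\theta_iN_i$.

Suppose $|\theta|\le r_0^{-2}$. Then $|\Phi|\le1$. Since $\sum_i N_i$ is constant, (2) gives
$$\operatorname{Var}\Phi=-\sum_{i<j}(\theta_i-\theta_j)^2\operatorname{Cov}(N_i,N_j)\ge(|\theta|/k)^2c_0r^4\ge c.$$
For an independent copy $\Phi'$, it follows that $|\mathbb Ee^{i\Phi}|^2=\mathbb E\cos(\Phi-\Phi')\le1-c$.

Otherwise $r=r_0$, and the cell has boundedly many completions. Positive variance gives a simple path $v_0,\dots,v_{j+1}$, with $j\ge1$, from the red skeleton to the blue skeleton through non-skeleton vertices. Attach $v_1,\dots,v_{j-1}$ to $v_0$ along this path. Complete the forest on all vertices other than $v_j$, which is possible because each can reach the cell boundary avoiding $v_j$.

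Now $v_j$ can be attached as a leaf to $v_{j-1}$ or to $v_{j+1}$. The two values of $\Phi$ differ by at least $c$ modulo $2\pi$. So again $|\mathbb Ee^{i\Phi}|\le1-c$.

The cells are conditionally independent and $\ell\ge cn\sqrt{|\theta|}$, so the two steps prove the bound. ∎

**Proposition 10.** Let $E$ be an event depending on the edges of a fixed square $Q\subset W$. The quantity
$$C\,\tau(G)\,n^{-2(k-1)}\,\mathbb P(T\in E)^{1/2}\tag{3}$$
is an upper bound for:

* (a) the number of forests in $\mathcal M\cap E$ with any given size vector, if the marks are at distance at least $d$ from $Q$;
* (b) the number of labelled forests in $E$ with size vector $a$, if $\min a_i\ge\alpha n^2$ and $|Q|<\alpha/2$.

For the sure event $E$, no square is needed.

*Proof.* (a) Take $V=W\setminus Q$, and let $H_0$ contain all vertices outside $V$. Then $\mathrm{sk}_{H_0}$ determines $E$. By Fourier inversion, Lemma 7(a) and Proposition 9, the count is at most
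$$C\tau(G)\int\min\big\{\mathbb P(T\in E),\,e^{-cn\sqrt{|\theta|}}\big\}\,d\theta .$$
Bounding the minimum by the geometric mean gives (3).

(b) Choose a compact $K\subset W\setminus Q$ that omits at most $2\alpha n^2/3$ vertices of $G$. For small $d$, each forest being counted belongs to $\mathcal M$ for at least $cn^{4k}$ choices of marks in $K$. There are $O(n^{4k})$ choices in all. Sum (a) over them. ∎

This proves the upper bound in Theorem 2.

## 4. An island of prescribed size

**Proposition 11.** Let $S\subset W$ be a polygon, and let $a/n^2\to\alpha\in(0,|S|)$. Then
$$\sum_{A\subset S,\ |A|=a}\tau(A)\,\tau(G\setminus A)\ge c\,\tau(G)\,n^{-2}.$$

*Proof.* We leave a small square unexplored, so that it contributes a smoothly distributed number of vertices to $A$. We then steer the rest of $A$ to approximately the required size.

*Geometry.* Choose a polygon $D\subset\operatorname{int}S$ of area $\alpha$. Moving a leftmost side gives polygons $D_t\subset\operatorname{int}S$ of area $\alpha+t$ for $|t|\le t_0$. Centre a square $Q$ at the midpoint of a rightmost side. Take it so small that $|3Q|<t_0$, that $5Q\subset\operatorname{int}S$, and that each $D_t\cap5Q$ is the left half of $5Q$.

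Choose thin horizontal rectangles $q_1,q_2$ inside the open left and right halves of $5Q$. Place marks $z_i\in q_i\cap\operatorname{int}Q$ and $x_i\in q_i\setminus4Q$. Colour label 1 red and label 2 blue.

A Lipschitz test function shows $R_{\rm eff}(q_1,q_2)\ge c$. By Lemmas 7(b) and 5(b), at least $c\tau(G)$ forests in $\mathcal M$ have $\xi_i\subset q_i$ and have all branches from $\partial Q$ inside $2Q$. These conditions are determined by the skeleton $\Xi$ of the marks and $\partial Q$.

*Smoothness.* Given $\Xi$, the completions inside and outside $Q$ are independent. Let $p(y)$ be the conditional probability that $\operatorname{int}Q$ has $y$ red vertices. Then
$$|p(y+1)-p(y)|\le L:=\int_{-\pi}^{\pi}|\theta|\,|\hat p(\theta)|\,d\theta .$$
Apply Proposition 9 with $V=\operatorname{int}Q$ and with $H_0$ containing all vertices outside $V$. That skeleton determines both $\Xi$ and the red count outside $V$. Hence
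$$\sum_{F\in\mathcal M}L\le C\tau(G)\int|\theta|e^{-cn\sqrt{|\theta|}}d\theta\le C\tau(G)n^{-4}.$$
By Markov's inequality, at least $c\tau(G)$ of the forests above also have $L\le Cn^{-4}$.

Fix the skeleton $\Xi$ of such a forest, and let $y_0$ maximise $p$. Since $p$ is supported on $O(n^2)$ values,
$$p(y)\ge c_1n^{-2}\quad\text{whenever }|y-y_0|\le c_1n^2,\tag{4}$$
with $c_1>0$ independent of $\Xi$.

*Steering.* Choose $\delta\ll c_1$. We apply Lemma 5(b) three times, revealing only branches outside $Q$.

First, reveal the branches from $3Q\setminus\operatorname{int}Q$, and require them to stay within $\delta$ of $3Q$. Let $b$ be the number of red vertices in $3Q\setminus\operatorname{int}Q$. Choose $t$ in the finite set $\delta\mathbb Z\cap[-t_0,t_0]$ so that
$$(b+y_0)/n^2+|D_t\setminus3Q|=\alpha+O(\delta).$$

Second, let $K_1$ be the set of points of $D_t\setminus3Q$ at distance at least $3\delta$ from the boundary of that set. It is connected, meets $\xi_1$, and has no revealed blue vertex within $\delta$. Require its branches to stay within $\delta$ of it. Then $K_1$ is red.

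Third, let $K_2$ be the band of points at distance between $3\delta$ and $4\delta$ from $D_t\cup3Q$. It is connected, meets $\xi_2$, and has no revealed red vertex within $\delta$. The same requirement makes $K_2$ blue.

These events have conditional probability at least $c$. On them, the red component is enclosed by $K_2$, so it lies in $S$. It has $a-y_0+O(\delta n^2)$ vertices outside $\operatorname{int}Q$, with an implied constant independent of $\delta$. By (4), its size is exactly $a$ with conditional probability at least $c_1n^{-2}$. ∎

## 5. Typical districts converge to domains

It suffices to prove each remaining assertion along some further subsequence of an arbitrary subsequence. So assume $a_i/n^2\to\alpha_i>0$.

A sequence of vertex sets *stabilises* if, for each closed rational square, the statement "all its lattice points belong to the set" is eventually true or eventually false. Its *kernel* is the union of the interiors of the squares for which it is eventually true.

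We may assume that $G_n$ stabilises. Its kernel lies between $W$ and $\overline W$ and has area $|W|$, so we replace $W$ by this kernel.

For random plans, write $A_I=\bigcup_{i\in I}A_i$. By compactness of $\{0,1\}^{\mathbb N}$ and Skorokhod's theorem, we can pass to a subsequence and couple the plans so that almost surely every $A_I$ stabilises. Call this a *stabilising coupling*, and let $U_I\subset W$ be the kernel of $A_I$.

**Proposition 12.** Suppose $Z(G;a)\ge c\tau(G)n^{-2(k-1)}$. In a stabilising coupling of $\pi_a$, almost surely:

* (a) for every $i$, $U_i$ is a domain and $A_i\to U_i$;
* (b) for some $i$, $U_{[k]\setminus\{i\}}$ is a domain and $G\setminus A_i$ converges to it.

*Proof.* Condition 3 of convergence is automatic, since removing a district adds at most one complementary component.

*Step 1: exceptional sets are small.* Put
$$B_1=W\setminus\bigcup_iU_i,\qquad B_2=W\setminus\bigcup_{i<j}U_{\{i,j\}}.$$
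We show that $B_1$ has area zero and that both coordinate projections of $B_2$ have length zero.

Fix a small square $Q\subset W$ and small $\eta\ll s$. By compactness, for large $n$ each point of $B_1\cap\frac12Q$ has two labels within distance $\eta$, and each point of $B_2\cap\frac12Q$ has three. No dual cycle fits in $B(z,2s)$, because it would enclose a whole district. So a point with two labels nearby is a single point of the dual forest.

Any three labels occur together on at most two unit faces, since otherwise the plane would contain a $K_{3,3}$ minor. So at most $k^3$ faces carry three or more labels. Planarity also forbids a face labelled $i,j,i,j$ in cyclic order with $i\ne j$. Away from those $k^3$ faces, the district boundaries are therefore disjoint dual paths, each separating a fixed pair of labels. Thus a point with three labels nearby is either within $2s$ of such a face or is a dual double point.

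By the hypothesis and Proposition 10(b), the conclusion of Lemma 6 holds for the dual forest with $\pi_a$-probability at least $1-C\sqrt\delta$. With at least that probability, it holds for infinitely many $n$. In that case $|B_1\cap\frac12Q|\le\delta$, and the projections of $B_2\cap\frac12Q$ have length at most $\delta+Cs$. Let $s,\delta\to0$, and cover $W$ by countably many squares $\frac12Q$.

Since $|U_I|\le\sum_{i\in I}\alpha_i$ for all $I$, it follows that equality holds for all $I$.

*Step 2: resistances inside a district are bounded.* Fix disjoint rational squares $q,q'$ with $2q,2q'\subset W$, and place two marks in each. If $2q\cup2q'\subset A_1$, Lemma 7(b) gives at least $c\tau(A_1)R^{A_1}_{\rm eff}(q,q')$ marked two-component forests of $A_1$.

Together with trees on the other districts, these give $(k+1)$-component forests of $G$, with $O(n^2)$ possible size vectors. Apply Proposition 10(a) for $k+1$, averaging over marks in the other districts as in part (b). There are at most $Cn^2\cdot\tau(G)n^{-2k}$ such forests. Dividing by $Z(G;a)$,
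$$\mathbb E\big[R^{A_1}_{\rm eff}(q,q')\,;\ 2q\cup2q'\subset A_1\big]\le C.\tag{5}$$

*Step 3: $U_1$ is connected.* Suppose $2q$ and $2q'$ lie in different components of $U_1$. We show that the resistance in (5) tends to infinity. By Fatou's lemma and countability, this proves (a).

Let $X_n$ be the union of the closed squares of side $1/n$ centred at lattice points outside $A_1$. It has at most $h$ components, for a constant $h$, and it is disjoint from the edges of $A_1$.

Take the squares of an $\eta$-grid that lie in the component of $U_1$ containing $q$. The boundary of their union is a mod 2 cycle that separates $q$ from $q'$ and lies within $\eta$ of the complement of $U_1$. For large $n$, move each of its vertices by at most $2\eta$ into $X_n$. Its edges become segments of length $O(\eta)$. A fixed path in $A_1$ from $q$ to $q'$ crosses these segments an odd number of times in total.

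View the segments as edges of a multigraph on the components of $X_n$. All degrees are even, so it decomposes into cycles of length at most $h$. Close up each cycle by curves in $X_n$. One of these closed curves is crossed an odd number of times, so it separates $q$ from $q'$. Therefore every path in $A_1$ from $q$ to $q'$ meets one of its at most $h$ segments.

Let $\psi$ be a logarithmic cutoff that vanishes within $\eta$ of these segments and equals 1 beyond distance $\sqrt\eta$. Its energy is $O(1/\log(1/\eta))$. Take the function equal to $\psi$ on the vertices reachable from $q$ without meeting the segments, and to zero elsewhere. It shows that $R^{A_1}_{\rm eff}(q,q')\ge c\log(1/\eta)$ for large $n$. As $\eta$ is arbitrary, the resistance diverges.

*Step 4: proof of (b).* Join labels $i,j$ if $U_{\{i,j\}}$ is connected. Each component of each $U_{\{i,j\}}$ equals $U_i$, $U_j$ or $U_i\cup U_j$ up to a null set, and the last case occurs only when $i,j$ are joined. These components cover $W\setminus B_2$.

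By Step 1, almost every horizontal and vertical line misses $B_2$, so the open set $W\setminus B_2$ is connected. Hence the graph on labels is connected. Let $i$ be a leaf of a spanning tree of this graph. All $U_j$ with $j\ne i$ then lie in one component of $U_{[k]\setminus\{i\}}$. They fill its area, so it has no other component. ∎

Now run the seed with a fixed size vector $a$. Put $R_0=G$ and $R_i=R_{i-1}\setminus A_i$.

**Proposition 13.** The seed succeeds with probability tending to one. Moreover:

* (a) Let $X_n(R)\in[0,\infty]$ be eventually bounded along every sequence of regions of size $|R_i|$ that converges to a domain. Then $X_n(R_i)$ is bounded in probability as $n\to\infty$.
* (b) $Z(G;a)\ge c\tau(G)n^{-2(k-1)}$, and the seed is warm for $\pi_a$.

*Proof.* We show by induction on $i$, for all $k$ and all convergent $G_n$, that for every $M_n\to\infty$ the probability of failing by step $i$ or having $X_n(R_i)>M_n$ tends to zero. The case $i=0$ is the hypothesis.

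By Proposition 11, the first split exists for large $n$ and satisfies the hypothesis of Proposition 12 with two districts. So in a stabilising coupling, $R_1$ converges to a domain almost surely. Apply the induction hypothesis to each such sequence, and use dominated convergence. This proves (a) and the claim about success.

For (b), put
$$X^{(i)}=\frac{\tau(R_i)}{n^2\,Z(R_i;\,a_{i+1},\,|R_i|-a_{i+1})}.$$
These are bounded in probability, by (a) and Proposition 11. Multiplying the probabilities of the successive splits, the seed gives a plan probability
$$\frac{n^{2(k-1)}}{\tau(G)}\prod_{j=1}^k\tau(A_j)\prod_{i=0}^{k-2}X^{(i)}.$$
For large $M$, the plans with $\prod_iX^{(i)}\le M$ have seed probability at least $1/2$. Summing over them gives the lower bound on $Z$. By Proposition 10(b), the density of the seed relative to $\pi_a$ is at most $C\prod_iX^{(i)}$, which gives warmth. ∎

This completes the proof of Theorem 2. The hypothesis of Proposition 12 therefore always holds.

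## 6. Almost invariant functions are almost constant

Let $Z_{ij}$ be the total weight of the balanced splits of $A_i\cup A_j$. Put
$$w_{ij}=\min\{1,\ n^2Z_{ij}/\tau(A_i\cup A_j)\}$$
if the union is connected, and $w_{ij}=0$ otherwise. Define
$$\mathcal E(f)=\sum_{i<j}\mathbb E_\pi\big[w_{ij}\operatorname{Var}(f\mid A_l,\ l\ne i,j)\big].$$
Define $\mathcal E_a$ in the same way for $\pi_a$, allowing only splits with sizes $(a_i,a_j)$.

**Proposition 14.** Let $G_n\to W$ and $a_i/n^2\to\alpha_i>0$. If $|f_n|\le1$ and $\mathcal E_a(f_n)\to0$, then $\operatorname{Var}_{\pi_a}f_n\to0$.

*Proof.* We use induction on $k$, over all domains. For $k=2$, Theorem 2 gives $w_{12}\ge c$, which suffices.

Let $k\ge3$, and suppose $\alpha_1$ is the smallest area. Drop the index $n$ from $f$, and put
$$f_i(A)=\mathbb E[f\mid A_i=A],\qquad v_i(A)=\operatorname{Var}(f\mid A_i=A).$$
Let $e_i(A)$ be the corresponding $(k-1)$-district form of $f(A,\cdot)$ on $G\setminus A$. Quantities conditioned on null events are set to zero. Then $\mathbb Ee_i(A_i)\le\mathcal E_a(f)\to0$. For deterministic sets $A^n$, the induction hypothesis says:
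$$G\setminus A^n\text{ converges to a domain and }e_i(A^n)\to0\quad\Longrightarrow\quad v_i(A^n)\to0.\tag{6}$$

*Step 1: island measures.* Write $\mu\lhd\nu$ if $\nu(B_n)\to0$ implies $\mu(B_n)\to0$. Let $\sigma_j$ be the law of district $j$ when it is split off $G$ first. By Proposition 13(b), $\sigma_j\lhd\operatorname{law}(A_j)$.

So $e_j\to0$ in $\sigma_j$-probability. Proposition 12(a) for two districts and (6) then give $v_j\to0$ in $\sigma_j$-probability. Choose $\varepsilon_n\to0$ with $\sigma_j(v_j>\varepsilon_n)\to0$ for all $j$.

A *$j$-disc* is a rational polygon $S\subset W$ with $\alpha_j<|S|<\alpha_j+\alpha_1$. Let $\nu_{j,S}$ be $\sigma_j$ conditioned on $A\subset S$. By Propositions 10 and 11, $\sigma_j(A\subset S)\ge c$. Pass to a subsequence along which all the limits
$$\varphi(j,S)=\lim_n\mathbb E_{\nu_{j,S}}f_j$$
exist.

Suppose $G\setminus A^n\to W'$, where $|A^n|=a_i$. Let $S\subset W'$ be a $j$-disc with $j\ne i$. We claim that
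$$\nu_{j,S}\lhd\operatorname{law}(A_j\mid A_i=A^n).\tag{7}$$

Write $R=G\setminus A^n$. For connected $A\subset S$, fix a spanning tree of $A$ and one edge leaving $A$. The ratio $\tau(G\setminus A)/\tau(G)$ is the probability that these are exactly the edges of $T$ touching $A$. By Lemma 4, applied to a slightly larger polygon, replacing $G$ by $R$ changes this ratio by a bounded factor. With Proposition 11, this gives
$$\nu_{j,S}(A)\le Cn^2\,\tau(A)\tau(R\setminus A)/\tau(R).$$
By Theorem 2 for $R$, the right side is at most $C$ times the probability of splitting $A$ off $R$ first. Proposition 13(b) for $R$ now proves (7).

*Step 2: each island determines the conditional mean.* Define
$$D_i(A)=e_i(A)+\sum_{j\ne i}\mathbb E\big[\,|f-f_j(A_j)|\,\mathbf 1\{v_j(A_j)\le\varepsilon_n\}\ \big|\ A_i=A\big].$$
Then $\mathbb ED_i(A_i)\le\mathcal E_a(f)+k\sqrt{\varepsilon_n}\to0$. In the setting of (7), we claim that
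$$D_i(A^n)\to0\quad\Longrightarrow\quad v_i(A^n)\to0\ \text{ and }\ f_i(A^n)\to\varphi(j,S).\tag{8}$$

The first conclusion is (6). Together with $D_i(A^n)\to0$, it shows that for each $\varepsilon>0$ the event
$$\{v_j(A_j)\le\varepsilon_n,\ \ |f_j(A_j)-f_i(A^n)|>\varepsilon\}$$
has vanishing probability given $A_i=A^n$. By (7), it has vanishing $\nu_{j,S}$-probability. So does $\{v_j>\varepsilon_n\}$. This proves (8).

*Step 3: disjoint discs give the same value.* Let $S$ be an $i$-disc and $S'$ a disjoint $j$-disc, with $i\ne j$. Take a stabilising coupling of $A^n\sim\sigma_i$. Along a subsequence, almost surely $D_i(A^n)\to0$ and $G\setminus A^n$ converges to its kernel.

If $A^n\subset S$ infinitely often, this kernel contains $S'$. So (8) gives
$$\big(f_i(A^n)-\varphi(j,S')\big)\mathbf 1\{A^n\subset S\}\to0\quad\text{almost surely.}$$
Taking expectations, $\varphi(i,S)=\varphi(j,S')$.

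*Step 4: all discs give the same value.* For a tree $t$ of adjacent squares of a rational grid, let $S(t)$ be obtained by shrinking the squares slightly and joining them by rectangles along the edges of $t$. This is a polygon. The construction shows that any subdomain of $W$ with area greater than $\alpha_j$ contains a $j$-disc.

Since $k\ge3$, the complement in $W$ of an $i$-disc is a domain of area greater than $\alpha_j$, for each $j\ne i$. By Step 3, nested 1-discs therefore have the same value, and every disc has the same value as some 1-disc.

Let $S,S'$ be 1-discs. Because $\alpha_1\le|W|/3$, we can choose a fine grid, a connected family $\mathcal U$ of its squares in $W$, and an integer $p\le|\mathcal U|/2$, such that:

* $S$ and $S'$ are each unions of at least $p$ squares of $\mathcal U$;
* $S(t)$ is a 1-disc for every tree $t$ in $\mathcal U$ with $p$ or $p+1$ squares.

Call two $p$-trees *neighbours* if they lie in a common $(p+1)$-tree. Neighbours have the same value.

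Any two $p$-subtrees of one spanning tree of $\mathcal U$ are linked by a chain of neighbours. To see this, repeatedly add an adjacent square nearest to the target subtree, and remove a square farthest from it. The removed square is a leaf, and the sum of the tree distances to the target decreases.

Two spanning trees differing by one edge exchange share a subtree with at least $|\mathcal U|/2\ge p$ squares. Edge exchanges connect all spanning trees. So all $p$-trees have the same value, and $\varphi(1,S)=\varphi(1,S')$. Write $\varphi$ for the common value.

*Step 5: conclusion.* Take a stabilising coupling of $\pi_a$, along a subsequence on which every $D_i(A_i)\to0$ almost surely. By Proposition 12(b), some $G\setminus A_i$ converges to a domain. That domain contains a $j$-disc with $j\ne i$. By (8),
$$\min_i\mathbb E[(f-\varphi)^2\mid A_i]\to0\quad\text{almost surely.}$$
For each $\varepsilon>0$,
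$$\mathbb E(f-\varphi)^2\le k\varepsilon+4\,\mathbb P\Big(\min_i\mathbb E[(f-\varphi)^2\mid A_i]>\varepsilon\Big).$$
Hence $\operatorname{Var}f\to0$. ∎

**Proposition 15.** In the setting of Theorem 1, if $|f_n|\le1$ and $\mathcal E(f_n)\to0$, then $\operatorname{Var}_\pi f_n\to0$.

*Proof.* Let $\mathcal A$ be the set of balanced size vectors. By Theorem 2, the law $\pi(a)$ of the size vector is within constant factors of uniform. Propositions 13 and 14 hold for every sequence of vectors in $\mathcal A$, and hence uniformly over $\mathcal A$.

Put $g(a)=\mathbb E_{\pi_a}f$. Fixing the sizes can only reduce the weights $w_{ij}$ and the expected conditional variances, so $\sum_a\pi(a)\mathcal E_a(f)\le\mathcal E(f)$. Proposition 14 gives $\|f-g\|_{L^2(\pi)}\to0$. Therefore $\mathcal E(g)\to0$.

Fix $a,i,j$, and run the seed with districts $i,j$ last. By Proposition 13 and Theorem 2, the following has $\pi_a$-probability at least $c$: the union $R=A_i\cup A_j$ is connected, and
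$$c\le n^2Z(R;b)/\tau(R)\le C$$
for every balanced pair of sizes $b$. On this event $w_{ij}\ge c$, and the resampled sizes are uniform up to constant factors.

Thus $\mathcal E(g)$ is at least $c$ times the Dirichlet form of $g$ for the chain on $\mathcal A$ that resamples a random pair of coordinates uniformly, keeping their sum. It remains to show that this chain has spectral gap at least $c(k)$.

After translating, reflecting and discarding unattainable values,
$$\mathcal A=\Big\{b\in\{0,\dots,h\}^k:\sum_i b_i=s\Big\},\qquad h\le s\le kh/2.$$
For bounded $h$ there are finitely many such chains, all irreducible.

For large $h$, call $b$ *central* if every coordinate is within $h/(4k^2)$ of $s/k$. With probability at least $c$, one step averages the largest and smallest coordinates up to a small multiple of $h$. So every state reaches a central one in $O_k(1)$ steps with probability at least $c$.

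The moves $(1,k),\dots,(k-1,k)$ take any central vector to any other with probability at least $ch^{-(k-1)}$. There are at least $ch^{k-1}$ central vectors. Doeblin's condition therefore holds uniformly, which gives the gap. ∎

## 7. Proofs of the main results

*Proof of Theorem 1.* The assertions about the seed follow from Proposition 13, since $\pi(a)$ is uniform up to constant factors.

Let $\Pi_{ij}$ be conditional expectation given the districts other than $i,j$. Each chain is the average over pairs of the operators $(1-p_{ij})I+p_{ij}\Pi_{ij}$. Here $p_{ij}=0$ for non-adjacent districts. For adjacent districts,
$$p_{ij}=1\ \text{ (heat-bath)},\qquad p_{ij}=\frac{Z_{ij}}{2m\,\tau(A_i\cup A_j)}\ \text{ (Reversible ReCom)}.$$
Since $p_{ij}$ depends only on the other districts, $P$ is self-adjoint on $L^2(\pi)$ with spectrum in $[0,1]$. Moreover,
$$\mathcal E(f)\le C\gamma_n\langle f,(I-P)f\rangle,$$
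where $\gamma_n=1$ for heat-bath ReCom and $\gamma_n=mn^2$ for Reversible ReCom.

Fix $\varepsilon>0$. By warmth, there is $M$ such that the truncated density $h=\min(d\mu_n/d\pi,M)$ has integral at least $1-\varepsilon$ for large $n$. Put $f=P^{t_n}h$, so $0\le f\le M$. The spectral theorem gives
$$\mathcal E(f)\le C\gamma_nM^2\max_{0\le\lambda\le1}\lambda^{2t_n}(1-\lambda)\le CM^2\gamma_n/t_n\to0.$$
By Proposition 15, $\operatorname{Var}_\pi f\to0$. Hence $\limsup_n\|\mu_nP^{t_n}-\pi\|_{TV}\le\varepsilon$. ∎

*Proof of Corollary 3.* (a) By Theorem 2, it suffices to show that $G$ has $\Theta(N^{k-1}\tau(G))$ forests with $k$ components. The upper bound follows by deleting $k-1$ edges from a spanning tree.

For the lower bound, isolate $k-1$ vertices whose $3\times3$ neighbourhoods are disjoint and lie in $G$. There are $\Theta(N^{k-1})$ choices. Deleting an edge that lies on a cycle of length at most 6 keeps at least a sixth of the spanning trees. Three such deletions make a chosen vertex a leaf, so removing it changes $\tau$ by a bounded factor.

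(b) The indicator of any union of communicating classes has $\mathcal E=0$. By Proposition 15, no such union has measure bounded away from both 0 and 1. So one class has measure $1-o(1)$.

(c) To split a region $R$ for the seed, draw a uniform spanning tree. At most $k$ subtrees of size $N/k$ can be cut off by a single edge, since such subtrees are disjoint. Select each with probability $1/k$, and accept with probability $1/|E(A,R\setminus A)|$.

This returns $A$ with probability $\tau(A)\tau(R\setminus A)/(k\tau(R))$. By Theorem 2 and Proposition 13(a), $O(N)$ trials complete the seed with probability at least $1-\delta/3$.

Then run $O(N)$ steps of Reversible ReCom, which by Theorem 1 brings the error to at most $\delta/3$. Each of the $O(N)$ trees can be sampled with error $N^{-3}$ in time $O(N\log^2N)$ [3], and processed in linear time. ∎
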